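# The Calderón problem for rough conductivities: weak–strong uniqueness below one derivative

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper shows that, in dimensions $n\ge3$, the boundary measurements of a regular conductivity cannot be reproduced by a rough one. The rough conductivity may be discontinuous and of large contrast, and its regularity may lie below the sharp threshold $W^{1,2}$ for uniqueness in the Calderón problem. In particular, no such conductivity is invisible.

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. For $M>1$, let $\mathcal C_M(\Omega)$ be the set of measurable scalar functions with $M^{-1}\le\gamma\le M$. For $0<s<1$, $W^{s,p}$ is the Sobolev–Slobodeckij space, and $W^{s,\infty}=C^{0,s}$.

**Definition.** The Dirichlet-to-Neumann map of $\gamma\in\mathcal C_M(\Omega)$ is the symmetric operator given by
$$\langle\Lambda_\gamma\phi,\phi\rangle=\min\Big\{\int_\Omega\gamma|\nabla u|^2:\ u\in H^1(\Omega),\ u|_{\partial\Omega}=\phi\Big\}.$$
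We call $\gamma$ *invisible* if $\gamma\not\equiv1$ and $\Lambda_\gamma=\Lambda_1$.

**Theorem 1.** *For $n\ge3$ and $M>1$ there is $\varepsilon=\varepsilon(n,M)\in(0,\frac12]$ with the following property. Let $\sigma,\gamma\in\mathcal C_M(\Omega)$, with $\sigma\in W^{1,3}(\Omega)$ and $\gamma\in W^{s,p}(\Omega)$, where $0<s\le1$, $1\le p\le\infty$ and*
$$sp>2-\varepsilon.\tag{1.1}$$
*Then $\Lambda_\gamma=\Lambda_\sigma$ implies $\gamma=\sigma$ on $\Omega$.*

Thus $\gamma$ may have an arbitrarily small positive number of derivatives, provided $p$ is large. Whatever its contrast, it may be any element of $W^{s,p}$ with $sp\ge2$, of $\bigcap_{p<2}W^{1,p}$, or of $\bigcap_{s<1}H^s$. The main step is a trace inequality, Theorem 2 in §3, which requires no regularity of $\gamma$. We do not decide whether an invisible conductivity exists in the full class $\mathcal C_M$.

Uniqueness for smooth conductivities is due to Sylvester and Uhlmann [22]. Greenleaf, Lassas and Uhlmann [10] treated conormal conductivities in $C^{1+\epsilon}$, and showed that a sufficiently singular potential hides the region it encloses. The same authors later produced invisible conductivities which are anisotropic and degenerate [11]. Lipschitz conductivities were handled in [13, 3], and $W^{1,n}$ for $n=3,4$ in [12]. In the plane, boundedness suffices [1].

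For $n\ge3$, Chen, Jiang, Liu and Tao proved the following ([4]; [5, Theorem 1.4]):

> **(U)** Two conductivities in $\mathcal C_M(\Omega)\cap W^{1,2}(\Omega)$ with the same Dirichlet-to-Neumann map are equal.

Uniqueness fails for bounded measurable conductivities [19], and in $W^{1,p}$ for $p<2$ [6]. Below one derivative it is known for $s-n/p>\sqrt3-1$ [5]; see also [18]. Rigidity of the Euclidean metric among nearby smooth metrics is proved in [17]. Theorem 1 asks more than (U) of one conductivity, and much less of the other than any of these positive results. It is consistent with [6], where neither conductivity is asserted to be regular.

We begin the proof by extending the conductivities. After lowering $s$, and replacing $p=\infty$ by a large finite exponent, we may assume
$$0<s<1<p<\infty,\qquad 2-\varepsilon<sp<2.\tag{1.2}$$
Since $sp>1$, almost every $x\in\partial\Omega$ is a Lebesgue point of $\gamma$ relative to $\Omega$, with value equal to the trace. Put $U_\delta=|\cdot-y_\delta|^{2-n}$, where $y_\delta$ lies on the axis of an exterior cone at $x$ and $|y_\delta-x|=\delta$. The Dirichlet principle and the Cauchy–Schwarz inequality give
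$$\frac{\big(\int_\Omega|\nabla U_\delta|^2\big)^2}{\int_\Omega\gamma^{-1}|\nabla U_\delta|^2}\le\langle\Lambda_\gamma U_\delta,U_\delta\rangle\le\int_\Omega\gamma|\nabla U_\delta|^2 .$$
The probability density $|\nabla U_\delta|^2/\int_\Omega|\nabla U_\delta|^2$ is at most $C\delta^{n-2}(\delta+|\cdot-x|)^{2-2n}$. Hence
$$\langle\Lambda_\gamma U_\delta,U_\delta\rangle\Big/\int_\Omega|\nabla U_\delta|^2\longrightarrow\gamma(x).$$
(This form of boundary determination [2] is taken from [5].) The same applies to $\sigma$, so the two traces agree.

Set $g=\frac12\log\gamma$ and $f=\frac12\log\sigma$. Extend $f$ to a compactly supported element of $W^{1,3}(\mathbb R^n)$ with $|f|\le\frac12\log M$. By (1.2) and boundedness, $f\in W^{s,p}$. Since $g-f$ has zero trace and $1/p<s<1$, its extension by zero lies in $W^{s,p}(\mathbb R^n)$. We obtain conductivities $e^{2g}$ and $e^{2f}$ on $\mathbb R^n$ which agree outside $\Omega$ and have the same Dirichlet-to-Neumann map on every large ball. By (U), it suffices to prove that $g\in H^1$.

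For smooth $\gamma$, the data determine the integral of the potential $q=\gamma^{-1/2}\Delta\gamma^{1/2}$, and $\int q=\int|\nabla g|^2$. For rough $\gamma$ this integral may be infinite, and exponentially growing solutions are not available. We use instead the Fredholm determinant of Faddeev's equation [9, 14]. It is determined by the data, and it can be bounded from above without inverting the Faddeev operator. Averaging it over complex frequencies of size $\tau$ will give
$$\int_{|k|\le\tau}|k|^2|\hat g(k)|^2\,dk\le C_1\tau^2\sup_{|y|\le1/\tau}\|g(\cdot+y)-g\|_{5/2}^{5/2}+B.\tag{1.3}$$
Low frequencies of $g$ enter the left side with a power $2$ and the right side with a higher power. This difference is what carries the argument below $H^1$.

Controlling a coefficient by one-sided bounds on a determinant is the idea of the sum rules in [7, 15, 16]. The averaging comes from [13]. Discarding large singular values, and averaging over radii as well as directions, are taken from [4, 5] and [18]. Liouville's transformation with a frequency-dependent mollifier appears in [20].

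In §2 we factor and estimate the determinant. In §3 we compute its averaged second variation and prove (1.3). In §4 we deduce that $g\in H^1$.

## 2. Determinants for bounded conductivities

In this section $g$ is real and measurable, $|g|\le\frac12\log M$, and $\gamma=e^{2g}$. We assume that $g$ is supported in $\{|x|\le\ell-2\}$, and write $D=\{|x|<\ell\}$. Constants $c,C$ depend only on $n$, $M$ and the exponents involved. **They do not depend on $\ell$.** We put
$$r=\tfrac52,\qquad \omega_p(g,t)=\sup_{|y|\le t}\|g(\cdot+y)-g\|_p .$$
Pairings are bilinear, and a superscript $t$ denotes transposition. We write $\|\cdot\|_{(p)}$ for the Schatten norms, and $\mu_1\ge\mu_2\ge\cdots$ for the approximation numbers of a bounded operator.

We use the theorems of Weyl and Lidskii and the following two inequalities; see [21].

- *Kato–Seiler–Simon:* $\|a(x)m(-i\nabla)\|_{(p)}\le C\|a\|_p\|m\|_p$ for $p\ge2$.
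- *Cwikel–Lieb–Rozenblum:* if $n\ge3$ and $Q\ge0$, a subspace of $\dot H^1(\mathbb R^n)$ on which $\int|\nabla u|^2\le\int Q|u|^2$ has dimension at most $C\int Q^{n/2}$.

For $\theta\in\mathbb R^n\setminus0$, let $\nu_\theta$ be the image of the measure $\frac12(2\pi)^{1-n}|\eta|^{-1}d\eta$ on $\{\eta\perp\theta,\ |\eta|<|\theta|\}$ under
$$\eta\mapsto\zeta=|\eta|\,\theta/|\theta|+i\eta .$$
Note that $\zeta\cdot\zeta=0$. If $G_0$ is the Newtonian kernel, Faddeev's Green function is
$$G_\theta(x)=G_0(x)-\int e^{\zeta\cdot x}d\nu_\theta(\zeta).\tag{2.1}$$
That is, $e^{-\theta\cdot x}G_\theta$ has Fourier transform $1/P$, where
$$P(\xi)=|\xi|^2-|\theta|^2-2i\theta\cdot\xi .$$
To check this, take $x_1$ along $\theta$ and transform in the other variables. Then $e^{-\theta\cdot x}G_\theta$ becomes
$$e^{-|\theta|x_1}\big(e^{-|\eta||x_1|}-\mathbf 1_{|\eta|<|\theta|}\,e^{|\eta|x_1}\big)/2|\eta|,$$
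which is the integrable fundamental solution of $-(\partial_1+|\theta|)^2+|\eta|^2$.

**Definition 2.1.** Let $u_\zeta$ solve $\nabla\cdot\gamma\nabla u_\zeta=0$ in $\mathbb R^n$, with $u_\zeta-e^{\zeta\cdot x}\in\dot H^1$. Then $S(\theta)$ is the operator on $L^2(\nu_\theta)$ with kernel
$$S(\zeta,\zeta')=\int_{\partial D}\big(e^{-\zeta\cdot x}\,\partial_nu_{\zeta'}-u_{\zeta'}\,\partial_ne^{-\zeta\cdot x}\big).$$

The Dirichlet-to-Neumann map on $D$ determines $u_\zeta$ outside $D$. It therefore determines $S(\theta)$.

We next make a partial Liouville transformation. Fix an even $\psi\in C_c^\infty(|x|<\frac12)$ with $\psi\ge0$ and $\int\psi=1$. Put
$$\varphi=\psi*\psi,\quad g_0=\varphi*g,\quad W=e^{g_0},\quad h=g-g_0,\quad b=\nabla g_0,\quad F=|h|+|b|.$$
Then $\|F\|_\infty\le C$ and $\|F\|_p\le C\omega_p(g,1)$. With $Jv=(\nabla v,v)$,
$$\int\gamma\,\nabla\frac vW\cdot\nabla\frac{v'}W=\int\nabla v\cdot\nabla v'+\int AJv\cdot Jv',\qquad
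A=\begin{pmatrix}(e^{2h}-1)I&-e^{2h}b\\-e^{2h}b^t&e^{2h}|b|^2\end{pmatrix}.\tag{2.2}$$
Let $A_1,A_2$ be the terms of degree one and two in the Taylor expansion of $A$ in $(h,b)$. Then
$$|A|\le CF,\qquad|A-A_1|\le CF^2,\qquad|A-A_1-A_2|\le CF^3.$$

Write $V=J^tAJ$. By (2.2), $-\Delta+V:\dot H^1\to\dot H^{-1}$ is invertible. On $L^2(D;\mathbb C^{n+1})$ define
$$\Gamma=J(-\Delta)^{-1}J^t,\qquad U=A-AJ(-\Delta+V)^{-1}J^tA=(1+A\Gamma)^{-1}A.$$
Sobolev's inequality gives $\|U\|\le C\ell^2$. Define Hilbert–Schmidt operators
$$E_+\phi=\int J(e^{\zeta\cdot x})\,\phi(\zeta)\,d\nu_\theta,\qquad (E_-\Phi)(\zeta)=\int_D\Phi\cdot J(e^{-\zeta\cdot x})\,dx.$$
Since $UJe^{\zeta\cdot x}=AJ(Wu_\zeta)$, Green's formula gives
$$S(\theta)=E_-UE_+ .\tag{2.3}$$
In particular $S(\theta)$ is of trace class.

From now on, either $\theta=0$ or $1\le|\theta|\le2$. Put $J_\pm v=((\nabla\pm\theta)v,v)$ and $V_\theta=J_-^tAJ_+$. Split $1/P=G+R$, where
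$$G=\frac{1-e^{-t_0P}}P,\qquad R=\frac{e^{-t_0P}}P .$$
We identify these functions with the corresponding Fourier multipliers. The short-range part $G$ can be summed exactly, whatever the contrast.

**Lemma 2.2.** *If $t_0=t_0(n,M)>0$ is small, then $G^{-1}+V_\theta:H^1\to H^{-1}$ is coercive, with constants depending only on $n$ and $M$.*

*Proof.* We have $G^{-1}=P+t_0^{-1}\chi(t_0P)$, where $\chi(z)=z/(e^z-1)$. With $y=t_0|\xi|^2$,
$$|t_0P-y|\le4t_0+4\sqrt{t_0y}.$$
Thus $t_0P$ avoids the poles of $\chi$, and $|\chi(t_0P)-\chi(y)|\le C\sqrt{t_0}$ with an absolute constant. By (2.2),
$$\operatorname{Re}\langle(P+V_\theta)v,\bar v\rangle=\int e^{2h}\big(|\nabla v-vb|^2-|\theta|^2|v|^2\big)\ge c\|\nabla v\|_2^2-C\|v\|_2^2 .$$
The function $\chi(y)+cy/2$ has a positive minimum on $[0,\infty)$. So for small $t_0$, adding $t_0^{-1}\chi(t_0P)$ gives the lower bound $\frac c2\|\nabla v\|_2^2+\|v\|_2^2$. ∎

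Fix this $t_0$ and put
$$\mathcal G=J_+GJ_-^t,\qquad T=A-AJ_+(G^{-1}+V_\theta)^{-1}J_-^tA=(1+A\mathcal G)^{-1}A .$$
By Mikhlin's theorem, $\mathcal G$ is bounded on $L^3$. By Lemma 2.2 there are operators $N_1,N_2$ on $L^2$, of norm at most $C$, such that
$$T=F^{1/2}N_1F^{1/2},\qquad T-A_1=FN_2F.\tag{2.4}$$
Finally, let
$$X=J_+|R|^{1/2},\qquad Y=R|R|^{-1/2}J_-^t,\qquad K(\theta)=YTX .$$
The symbols of $X$ and $Y$ are square integrable. So $\mathbf 1_DX$ and $Y\mathbf 1_D$ are Hilbert–Schmidt, and $K(\theta)$ is of trace class on $L^2(\mathbb R^n)$. The operator $K(0)$ is self-adjoint.

**Proposition 2.3.** *The operator $1+K(0)$ is invertible, and for $1\le|\theta|\le2$,*
$$\det(1+K(\theta))=\det(1+K(0))\,\det(1-S(\theta)).\tag{2.5}$$
*For almost every such $\theta$ this is nonzero. Then, for all $j$,*
$$e^{-C\ell}\le\frac{1+\mu_j\big((1+K(\theta))^{-1}\big)}{1+\mu_j\big((1-S(\theta))^{-1}\big)}\le e^{C\ell}.\tag{2.6}$$

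*Proof.* Work on $L^2(D;\mathbb C^{n+1})$, and use a subscript $0$ for the operators belonging to $\theta=0$. The kernel of $\int_0^{t_0}e^{t\Delta}dt$ has Gaussian decay, so $e^{\theta\cdot x}\mathcal Ge^{-\theta\cdot x}=\mathcal G_0$. By (2.1),
$$e^{\theta\cdot x}(\mathcal G+XY)e^{-\theta\cdot x}=\Gamma-E_+E_-,\qquad\mathcal G_0+X_0Y_0=\Gamma.$$
Hence $1+T_0X_0Y_0=(1+A\mathcal G_0)^{-1}(1+A\Gamma)$ is invertible, and
$$e^{\theta\cdot x}(1+TXY)e^{-\theta\cdot x}=(1+T_0X_0Y_0)(1-UE_+E_-).$$
Taking determinants and using (2.3) proves (2.5).

For a unit vector $e$, the substitution $\zeta\mapsto\tau\zeta$ shows that $\det(1-S(\tau e))$ is an entire function of $\tau$, equal to $1$ at $\tau=0$. Its zeros are therefore discrete. Away from them, the operator $\Theta=(1+A(\Gamma-E_+E_-))^{-1}A$ satisfies
$$\Theta=U+UE_+(1-S)^{-1}E_-U,\qquad e^{-\theta\cdot x}\Theta e^{\theta\cdot x}=T-TX(1+K)^{-1}YT .$$
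Conversely,
$$(1-S)^{-1}=1+E_-\Theta E_+,\qquad(1+K)^{-1}=1-Ye^{-\theta\cdot x}\Theta e^{\theta\cdot x}X .$$
All the factors other than $\Theta$ and the two inverses have norm at most $e^{C\ell}$ after restriction to $D$. This gives (2.6). ∎

We decompose
$$K=K_1+K_2,\qquad K_1=YA_1X,\qquad K_2=Y(T-A_1)X.$$
Let $\mathbb E$ denote the average over $\theta=\tau e$, with $\tau$ uniform in $[1,2]$ and $e$ uniform in $S^{n-1}$.

**Proposition 2.4.** (i) *For $2<p<4$,*
$$\mathbb E\|K_1\|_{(p)}^p+\sup_{1\le|\theta|\le2}\|K_2\|_{(p/2)}^{p/2}\le C\omega_p(g,1)^p.$$

(ii) *For $\theta=0$, $\ \|K_1\|_{(r)}^r+\|K_2\|_{(r/2)}^{r/2}\le C\omega_r(g,1)^r$.*

(iii) *In both cases, $\big|\operatorname{tr}K_2-\operatorname{tr}Y(A_2-A_1\mathcal GA_1)X\big|\le C\omega_r(g,1)^r$.*

*Proof.* The entries of the symbols of $X$ and $Y$ are bounded by $Cw$, where
$$w=|P|^{-1/2}e^{-t_0|\xi|^2/4}.$$
For $1\le|\theta|\le2$, $P$ vanishes simply on a sphere of codimension two, so $w$ is bounded in $L^p$ for $p<4$. For $\theta=0$ we have $w\in L^r$, because $r<n$. The estimates for $K_2$ now follow from (2.4), Hölder's inequality and the Kato–Seiler–Simon inequality.

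When $\theta=0$, each term of $K_1$ consists of $h$ or a component of $b$ between a bounded multiplier and a multiplier in $L^r$. This proves (ii).

For (i), integration by parts gives
$$\int A_1J_+v\cdot J_-v'=\int2h\,(\nabla+\theta)v\cdot(\nabla-\theta)v'+(\Delta g_0)\,vv' .$$
So it suffices to estimate $w\,h\,w$ and $w\,(\Delta g_0)\,w$. With $\alpha_y=\delta_0-\delta_y$, we have
$$h=\tfrac12\int\varphi(y)\,\alpha_y*(\alpha_{-y}*g)\,dy,\qquad\Delta g_0=\sum_i\partial_i\psi*(\partial_i\psi*g).$$
The functions in parentheses have $L^p$ norm at most $C\omega_p(g,1)$. It remains to prove
$$\mathbb E\|w\,(\alpha*a)\,w\|_{(p)}^p\le C\|a\|_p^p\tag{2.7}$$
for measures $\alpha$ on the unit ball with zero mass and total variation at most $C$.

Apply Stein interpolation to $a\mapsto w^z(\alpha*a)w^z$, for $0\le\operatorname{Re}z\le p/2$, after truncating $w$. On $\operatorname{Re}z=0$, the operator norm is at most $C\|a\|_\infty$. On $\operatorname{Re}z=p/2$, the mean square of the Hilbert–Schmidt norm is
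$$C\int|\hat\alpha|^2|\hat a|^2I(k)\,dk,\qquad I(k)=\mathbb E\int w(\xi)^pw(\xi+k)^p\,d\xi .$$
Since $|\hat\alpha(k)|\le C\min(1,|k|)$, the value $z=1$ gives (2.7) once we show that $I(k)\le C(1+|k|^{2-p})$.

Put $\xi'=\xi+k$. If $|\xi|$ or $|\xi'|$ lies outside $[\frac12,3]$, the corresponding factor of $w$ is bounded, and this region contributes at most $C$. Elsewhere we use
$$w(\xi)^p\le C\big||\xi|^2-\tau^2\big|^{-\beta}|e\cdot\xi|^{-\beta},\qquad\beta=p/4\in(\tfrac12,1).$$
The average over $\tau$ of the two radial factors is at most $C\big||\xi|^2-|\xi'|^2\big|^{1-2\beta}$. The average over $e$ of the two angular factors is at most $C|\xi\wedge\xi'|^{1-2\beta}$, as one sees by projecting $e$ onto the plane of $\xi,\xi'$ and using polar coordinates. Separating the components of $\xi$ along and across $k$, we get
$$\int_{|\xi|\le3}\big|2\xi\cdot k+|k|^2\big|^{1-2\beta}|\xi\wedge k|^{1-2\beta}d\xi\le C|k|^{2-4\beta}=C|k|^{2-p}.$$
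This proves (i).

For (iii), $XY$ is an absolutely convergent integral of rank-one operators formed from plane waves. Thus, for bounded $N=\mathbf 1_DN\mathbf 1_D$,
$$|\operatorname{tr}YNX|\le C\|N\|_{L^\infty\to L^1}.$$
Since $T=A-A\mathcal GA+A\mathcal GT\mathcal GA$, the operator to be estimated is
$$N=(A-A_1-A_2)-(A-A_1)\mathcal GA-A_1\mathcal G(A-A_1)+A\mathcal GT\mathcal GA .$$
Each term has norm at most $C\|F\|_3^3\le C\|F\|_r^r$, by Hölder's inequality and the $L^3$ bound for $\mathcal G$. For the last term, use (2.4) and
$$\|F^{1/2}\mathcal GA\Phi\|_2\le C\|F\|_3^{3/2}\|\Phi\|_\infty ,$$
together with the same bound for $\mathcal G^t$. ∎

**Lemma 2.5.** *Let $L=L_1+L_2$, with $L_1,L_2$ of trace class, and put $E=\|L_1\|_{(r)}^r+\|L_2\|_{(r/2)}^{r/2}$. Then*
$$\log|\det(1+L)|\le\operatorname{Re}\big(\operatorname{tr}L-\tfrac12\operatorname{tr}L_1^2\big)+CE .$$
*If $\|(1+L)^{-1}\|\le C_0$, the reverse inequality holds with $-C'E$ in place of $CE$, where $C'$ depends only on $C_0$.*

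*Proof.* Write $L_1=L'+L''$, where $L''$ contains the singular values greater than $\frac12$. Then $\|L''\|_{(p)}^p\le CE$ for $1\le p\le2$. So $\operatorname{tr}L_1^2-\operatorname{tr}L'^2=O(E)$, and
$$\log\det(1+L')=\operatorname{tr}L'-\tfrac12\operatorname{tr}L_1^2+O(E).$$
Put $Z=(1+L')^{-1}(L''+L_2)$. Then $1+L=(1+L')(1+Z)$ and $\|Z\|_{(5/4)}^{5/4}\le CE$. Moreover,
$$|\operatorname{tr}Z-\operatorname{tr}(L''+L_2)|=|\operatorname{tr}L'Z|\le\|L'\|_{(5)}\|Z\|_{(5/4)}\le CE .$$
Now sum the inequality $\log|1+\lambda|\le\operatorname{Re}\lambda+C|\lambda|^{5/4}$ over the eigenvalues of $Z$, using the theorems of Lidskii and Weyl.

If $\|(1+L)^{-1}\|\le C_0$, these eigenvalues satisfy $|1+\lambda|\ge2/(3C_0)$. On that set, $\big|\log|1+\lambda|-\operatorname{Re}\lambda\big|\le C'|\lambda|^{5/4}$. ∎

Define
$$\mathcal T(\theta)=\operatorname{Re}\Big(\operatorname{tr}K_1+\operatorname{tr}Y(A_2-A_1\mathcal GA_1)X-\tfrac12\operatorname{tr}K_1^2\Big),\qquad\mathcal E(\theta)=\|K_1\|_{(r)}^r+\omega_r(g,1)^r .$$

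**Proposition 2.6.** *Let $1\le|\theta|\le2$.*

(i) *If $\operatorname{rank}Z\le\rho$ and $\|Z\|\le1$, then*
$$\log|\det(1+K(\theta)+Z)|\le\mathcal T(\theta)+C\mathcal E(\theta)+C\rho .$$

(ii) *There is an operator $\Phi$, with $\|\Phi\|\le e^{C\ell}$ and $\operatorname{rank}\Phi\le C\big(\|K_1\|_{(3)}^3+\omega_3(g,1)^3\big)$, such that*
$$\log|\det(1+K(\theta)-\Phi)|\ge\mathcal T(\theta)-C\mathcal E(\theta).$$

(iii) *The operator $1+K(0)$ is positive, and*
$$|\log\det(1+K(0))-\mathcal T(0)|\le C\omega_r(g,1)^r.$$

*Proof.* For (i), apply Lemma 2.5 with $L_1=K_1$ and $L_2=K_2+Z$, and use Proposition 2.4.

For (ii), let $\Phi$ be the sum of the parts of $K_1$ and $K_2$ whose singular values exceed $\frac14$. The rank bound follows from Proposition 2.4(i) with $p=3$. We have $\|K-\Phi\|\le\frac12$ and $\|\Phi\|_{(1)}+\|\Phi\|_{(r/2)}^{r/2}\le C\mathcal E$. Apply the reverse inequality of Lemma 2.5 with $L_2=K_2-\Phi$.

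For (iii), let $N(\kappa)$ be the number of eigenvalues of $1+K(0)$ which are at most $\kappa$. We claim that, for some $\kappa_0=\kappa_0(n,M)\in(0,\frac12]$,
$$N(\kappa)\le C\kappa^{n/2}\int|b|^n,\qquad0<\kappa\le\kappa_0.\tag{2.8}$$
Given $\phi\in L^2$, put
$$v_1=-(G^{-1}+V)^{-1}VR^{1/2}\phi,\qquad v=R^{1/2}\phi+v_1,\qquad u=v/W,$$
and let $\mathcal N=\|\phi\|_2^2+\|G^{-1/2}v_1\|_2^2$. The definition of $T$ and (2.2) give
$$\langle(1+K(0))\phi,\bar\phi\rangle=\mathcal N+\langle Vv,\bar v\rangle=\big(\mathcal N-\|\nabla v\|_2^2\big)+\int\gamma|\nabla u|^2 .$$
Since $R+G=|\xi|^{-2}$, the Cauchy–Schwarz inequality gives $\|\nabla v\|_2^2\le\mathcal N$. So both terms on the right are nonnegative.

Suppose the left side is at most $\kappa\|\phi\|_2^2$, with $\kappa\le\frac12$. Then $\|\phi\|_2^2\le\mathcal N\le2\|\nabla v\|_2^2$, and
$$\int\gamma|\nabla u|^2\le2\kappa\|\nabla v\|_2^2\le C\kappa\big(\|\nabla u\|_2^2+\|bu\|_2^2\big).$$
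For small $\kappa$, the linear map $\phi\mapsto u$ therefore sends the spectral subspace injectively into a space on which $\|\nabla u\|_2^2\le C\kappa\|bu\|_2^2$. The Cwikel–Lieb–Rozenblum inequality proves (2.8). Letting $\kappa\to0$ shows that $1+K(0)>0$.

Let $\Pi\ge0$ be the finite-rank operator which raises every eigenvalue of $1+K(0)$ below $\kappa_0$ to $\kappa_0$. Then $\|\Pi\|\le1$ and $\operatorname{rank}\Pi\le N(\kappa_0)$. Adding $\Pi$ increases the logarithm of the determinant by $\int_0^{\kappa_0}N(\kappa)\,d\kappa/\kappa$. By (2.8), both this increase and $N(\kappa_0)$ are at most $C\int|b|^n\le C\omega_r(g,1)^r$. Now apply both halves of Lemma 2.5 with $L_2=K_2+\Pi$, and use Proposition 2.4(ii), (iii). ∎

## 3. The trace inequality

In this section we show that the terms $\mathcal T$ have a sign after averaging, and then compare two conductivities with the same data.

**Proposition 3.1.** *For $g$ as in §2,*
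$$\mathcal T(0)-\mathbb E\,\mathcal T(\theta)=\int m(k)|\hat g(k)|^2dk,\qquad c|k|^2\mathbf 1_{|k|\le1}\le m(k)\le C|k|^2 .$$

*Proof.* Replace $g$ by $zg$, with $z$ real and small. All the operators of §2 are analytic in $z$, and
$$K(\theta)=zK_1+z^2Y(A_2-A_1\mathcal GA_1)X+O(z^3)$$
in trace norm. So $\mathcal T(\theta)$ is the sum of the first two Taylor coefficients of $\log|\det(1+K(\theta))|$. Write $S=zS_1+z^2S_2+O(z^3)$. By (2.5),
$$\mathcal T(0)-\mathcal T(\theta)=\operatorname{Re}\big(\operatorname{tr}S_1+\operatorname{tr}S_2+\tfrac12\operatorname{tr}S_1^2\big).$$

The average of $\int e^{\zeta\cdot x}d\nu_\theta$ over the direction of $\theta$ is a radial entire harmonic function, hence a constant. By (2.3), the average of $\operatorname{tr}S$ is therefore a multiple of $\int UJ1\cdot J1$. This is the total current of the solution $u=1$, which is zero for every $z$. Thus
$$\mathbb E\operatorname{tr}S_1=\mathbb E\operatorname{tr}S_2=0.$$

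For harmonic $v,v'$ we have $\int A_1Jv\cdot Jv'=\int g\,\Delta(vv')$. Write $\zeta=|\eta|e+i\eta$ and $\zeta'=|\eta'|e+i\eta'$. Then
$$(\zeta'-\zeta)\cdot(\zeta'-\zeta)=-\kappa^2,\qquad\kappa^2=2\big(|\eta||\eta'|-\eta\cdot\eta'\big)\ge0,$$
and so
$$\operatorname{tr}S_1^2=\iint\kappa^4\iint g(x)g(y)\,e^{(\zeta'-\zeta)\cdot(x-y)}\,dx\,dy\;d\nu_\theta(\zeta)\,d\nu_\theta(\zeta').$$
The average of $e^{(\zeta'-\zeta)\cdot x}$ over rotations is the radial solution of $(\Delta+\kappa^2)u=0$ with $u(0)=1$. This is the mean of $e^{ik\cdot x}$ over $|k|=\kappa$. Hence the average of the inner double integral is the mean of $|\hat g(k)|^2$ over $|k|=\kappa$.

It remains to find the distribution of $\kappa$. Put $\lambda=|\eta|$ and $\lambda'=|\eta'|$, and let $\vartheta$ be the angle between $\eta$ and $\eta'$. Then $\kappa=2\sqrt{\lambda\lambda'}\sin(\vartheta/2)$, and the measure is a constant times
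$$(\lambda\lambda')^{n-3}\sin^{n-3}\vartheta\;d\lambda\,d\lambda'\,d\vartheta.$$
Changing variables from $\vartheta$ to $\kappa$ gives
$$m(k)=c_n|k|^2\int_1^2\!\!\int_0^\tau\!\!\int_0^\tau\Big(\lambda\lambda'-\frac{|k|^2}4\Big)_+^{(n-4)/2}d\lambda\,d\lambda'\,d\tau,\qquad c_n>0,$$
where the integrand is zero when $\lambda\lambda'\le|k|^2/4$. For every $n\ge3$ the triple integral is bounded above, and it is bounded below for $|k|\le1$. ∎

**Theorem 2.** *Let $g$ and $f$ be real measurable functions on $\mathbb R^n$, $n\ge3$, supported in $\{|x|\le\ell_0\}$, where $\ell_0\ge1$, and bounded in absolute value by $\frac12\log M$. Suppose that $f\in W^{1,3}$, and that $e^{2g}$ and $e^{2f}$ have the same Dirichlet-to-Neumann map on $\{|x|<\ell_0\}$. Then, for every $\tau\ge1$,*
$$\int_{|k|\le\tau}|k|^2|\hat g(k)|^2dk\le C_1\tau^2\,\omega_{5/2}(g,1/\tau)^{5/2}+B,\tag{3.1}$$
*where $C_1=C_1(n,M)$ and*
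$$B=C_1\Big(\|\nabla f\|_2^2+\|\nabla f\|_{5/2}^{5/2}+\ell_0\|\nabla f\|_3^3\Big).$$

*Proof.* Apply §2 to $\tilde g=g(\cdot/\tau)$ and $\tilde f=f(\cdot/\tau)$, with $\ell=\ell_0\tau+2$. We mark the associated objects with subscripts $g$ and $f$. By hypothesis, $S_g(\theta)=S_f(\theta)$.

Fix $\theta$ for which the determinants in (2.5) are nonzero. Let $\Phi$ be given by Proposition 2.6(ii) for $\tilde f$, and put $\rho=\operatorname{rank}\Phi$. By Weyl's inequality, followed by (2.6) for both conductivities,
$$\begin{aligned}\frac{|\det(1+K_f-\Phi)|}{|\det(1+K_f)|}&\le\prod_{j\le\rho}\Big(1+\|\Phi\|\,\mu_j\big((1+K_f)^{-1}\big)\Big)\\&\le e^{C\ell\rho}\prod_{j\le\rho}\Big(1+\mu_j\big((1+K_g)^{-1}\big)\Big).\end{aligned}$$

Those of the last $\mu_j$ which exceed $1$ are singular values of $(1+K_g)^{-1}$, with singular vectors. Let $Z$ be the partial isometry sending the corresponding left singular vectors to the right ones. Then $\operatorname{rank}Z\le\rho$, and
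$$\frac{|\det(1+K_g+Z)|}{|\det(1+K_g)|}=\big|\det\big(1+Z(1+K_g)^{-1}\big)\big|\ge2^{-\rho}\prod_{j\le\rho}\Big(1+\mu_j\big((1+K_g)^{-1}\big)\Big).$$
Combining these two inequalities with (2.5), we obtain
$$\frac{|\det(1+K_f(\theta)-\Phi)|}{\det(1+K_f(0))}\le e^{C\ell\rho}\,\frac{|\det(1+K_g(\theta)+Z)|}{\det(1+K_g(0))}.$$

Take logarithms and apply Proposition 2.6. For almost every $\theta$,
$$\mathcal T_g(0)-\mathcal T_g(\theta)\le\mathcal T_f(0)-\mathcal T_f(\theta)+C\mathcal E_g(\theta)+C\mathcal E_f(\theta)+C\ell\big(\|K_{1,f}\|_{(3)}^3+\omega_3(\tilde f,1)^3\big).$$
Now average, using Propositions 2.4(i) and 3.1:
$$\int_{|k|\le1}|k|^2\big|\hat{\tilde g}\big|^2dk\le C\Big(\omega_r(\tilde g,1)^r+\|\nabla\tilde f\|_2^2+\|\nabla\tilde f\|_r^r+\ell\|\nabla\tilde f\|_3^3\Big).$$
The left side equals $\tau^{n-2}\int_{|k|\le\tau}|k|^2|\hat g|^2$. On the right,
$$\omega_r(\tilde g,1)^r=\tau^n\omega_r(g,1/\tau)^r,\qquad\|\nabla\tilde f\|_p^p=\tau^{n-p}\|\nabla f\|_p^p,\qquad\ell\le3\ell_0\tau.$$
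Dividing by $\tau^{n-2}$ gives (3.1). ∎

## 4. Regularity and uniqueness

We now show that (3.1) improves the regularity of $g$. The argument is a form of hole filling [23], carried out in the frequency variable.

**Proposition 4.1.** *There is $\varepsilon=\varepsilon(n,M)\in(0,\frac12]$ with the following property. Suppose that $g$ is compactly supported, $|g|\le\frac12\log M$, and (3.1) holds for all $\tau\ge1$ and some $B\ge0$. If $g\in W^{s,p}(\mathbb R^n)$, with $s,p$ as in (1.2), then $g\in H^1$ and*
$$\|\nabla g\|_2^2\le C(n,M)\,B.$$

*Proof.* Let $g=\sum_{j\in\mathbb Z}g_j$ be a Littlewood–Paley decomposition, with $\hat g_j$ supported in $2^{j-1}\le|k|\le2^{j+1}$. Put
$$x_j=\|g_j\|_2^2,\qquad y_j=\|g_j\|_r^r,\qquad z_j=\|g_j\|_p^p,\qquad a=sp .$$
These three sequences are bounded, and $\sum_j2^{aj}z_j<\infty$. Since $\|g_j\|_\infty\le C$, we have
$$y_j\le Cx_j,\qquad y_j\le\delta x_j+C_\delta z_j\quad\text{for every }\delta>0.\tag{4.1}$$

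For $\kappa>0$, let $\phi_\kappa(l)=2^{9l/4}$ for $l\le0$, and $\phi_\kappa(l)=2^{\kappa l}$ for $l>0$. We have
$$\omega_r(g,2^{-m})\le C\sum_j\min(1,2^{j-m})\|g_j\|_r.$$
Since $9/4<r$, Hölder's inequality and (3.1) give, for all $m\ge0$,
$$\sum_{j<m}2^{2j}x_j\le C_\kappa\,2^{2m}\sum_j\phi_\kappa(j-m)\,y_j+CB.\tag{4.2}$$
If a positive sequence $(v_m)$ satisfies $2^{2\kappa}\le v_{m+1}/v_m\le4$, then summing two geometric series gives
$$\sum_mv_m\,\phi_\kappa(j-m)\le C_\kappa v_j .\tag{4.3}$$

We first prove that
$$\sum_j2^{aj}x_j<\infty.\tag{4.4}$$
Since $g$ is bounded, compactly supported and in $W^{s,p}$, we have $\sum_j2^{2\kappa j}x_j<\infty$ for some $\kappa\in(0,\frac12]$. For $N\ge1$, take $v_m=\min(2^{am},N2^{2\kappa m})$. Keep only the term $j=m-1$ on the left of (4.2), multiply by $2^{-2m}v_m$, and sum over $m\ge0$. Using (4.3), (4.1) and $a<2$, we get
$$\sum_jv_jx_j\le C'\sum_jv_jy_j+C'\le C'\delta\sum_jv_jx_j+C'C_\delta\sum_j2^{aj}z_j+C'.$$
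Here $C'$ may depend on $g$, $\kappa$, $a$ and $B$, but not on $N$ or $\delta$. The left side is finite. Choosing $\delta$ small and letting $N\to\infty$ proves (4.4).

Now take $\kappa=\frac12$, so that the constants in (4.2) and (4.3) depend only on $n$ and $M$. For an integer $m_0\ge0$, put
$$v_j=2^{2j}\,2^{(a-2)(j-m_0)_+}.$$
Since $\frac32<a<2$, the estimate (4.3) applies. Multiply (4.2) by $2^{(a-2)(m-m_0)}$ and sum over $m\ge m_0$. On the left, the coefficient of $x_j$ is
$$2^{2j}\sum_{m\ge\max(m_0,\,j+1)}2^{(a-2)(m-m_0)}\ge\frac{c\,v_j}{2-a}.$$
On the right, (4.3) and (4.1) give at most $C\sum_jv_jx_j+CB/(2-a)$. Consequently,
$$\sum_jv_jx_j\le C_2(2-a)\sum_jv_jx_j+C_2B,\qquad C_2=C_2(n,M).$$
The sum is finite by (4.4). Set $\varepsilon=\min\big(\frac12,\frac1{2C_2}\big)$. Then $\sum_jv_jx_j\le2C_2B$ for every $m_0$. Letting $m_0\to\infty$ gives $\sum_j2^{2j}x_j\le2C_2B$. ∎

We can now finish the proof of Theorem 1. Take $\varepsilon$ from Proposition 4.1, and let $g,f$ be the extensions constructed in §1. Theorem 2 gives (3.1), and Proposition 4.1 gives $g\in H^1$. Thus both conductivities belong to $W^{1,2}(\Omega)$, and (U) implies $\gamma=\sigma$. ∎

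When $\sigma=1$ we may take $f=0$. Then $B=0$, and Proposition 4.1 gives $g=0$ directly. So the absence of invisible conductivities in the range (1.1) does not depend on (U).

**Remark.** The proof uses $sp>2-\varepsilon$ because $C_1$ may be large. Where $g$ oscillates by an amount of order one, the two sides of (3.1) are comparable, and only the factor $1/(2-a)$ separates them. We have no argument for smaller $sp$ at arbitrary contrast.

In physical terms, an isotropic body of finite contrast cannot pass for a regular one by means of mild roughness, or by means of defects concentrated on very thin sets. For example, suppose that $\gamma\in\mathcal C_M(\Omega)$ is locally Lipschitz off a compact set $\Sigma$, with $|\nabla\gamma|\le C/\operatorname{dist}(\cdot,\Sigma)$. If $\Sigma$ has upper Minkowski dimension less than $n-2+\varepsilon$, then $\gamma\in W^{1,p}$ for some $p>2-\varepsilon$, and $\gamma$ is not invisible. In three dimensions, singularities of this kind at points or along smooth curves never suffice, whatever the contrast.
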